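\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{main}{Main Theorem}
\newtheorem*{struct-lem}{Structural Lemma}
\newtheorem*{dec-lem}{Decoding Lemma}
\newcommand\M{\mathcal{M}}
\newcommand\F{\mathcal{F}}
\newcommand\ex{\operatorname{ex}}
\newcommand\cost{\operatorname{cost}}

\begin{document}
\title{Acyclic edge-coloring of graphs of constant girth:\\
$\Delta+1$ colors suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper edge-coloring is \emph{acyclic} if no cycle receives only two colors.
Fiam\v{c}\'{i}k, and later Alon, Sudakov, and Zaks, conjectured that every graph
of maximum degree $\Delta$ has an acyclic edge-coloring with $\Delta+2$ colors.
Alon, Sudakov, and Zaks proved this when the girth is at least
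$c\Delta\log\Delta$. We prove it for all graphs whose girth exceeds an absolute
constant, independent of $\Delta$. In fact $\Delta+1$ colors suffice, which is
optimal for regular graphs. The Linear Arboricity Conjecture follows for the
same graphs.
\end{abstract}

\section{Introduction}

Our graphs are finite and simple, and $\Delta$ denotes the maximum degree of the
graph $G$ being colored. An edge-coloring is \emph{proper} if each color class
is a matching. It is \emph{acyclic} if, in addition, every two color classes
together form a forest. The least number of colors in such a coloring is the
\emph{acyclic chromatic index} $\chi'_a(G)$. The \emph{girth} of a graph is the
length of its shortest cycle. Call a graph \emph{$g$-sparse} if none of its
subgraphs on at most $g$ vertices has more edges than vertices. Every graph of
girth greater than $g$ is $g$-sparse. A $g$-sparse graph may also have short
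cycles, provided they are far apart.

\begin{main}
There is an absolute constant $g$ such that every $g$-sparse graph $G$ has
$\chi'_a(G)\le\Delta+1$. In particular, this holds for every graph of girth
greater than $g$.
\end{main}

Equality holds whenever $G$ is also regular and $\Delta\ge2$. Indeed, with only
$\Delta$ colors every class would be a perfect matching, and the union of two
disjoint perfect matchings contains a cycle.

The central problem on acyclic edge-coloring is the following conjecture of
Fiam\v{c}\'{i}k~\cite{fiamcik} and of Alon, Sudakov, and Zaks~\cite{ASZ}.

\begin{conj}
\label{conj1}
For all graphs $G$, we have $\chi'_a(G)\le\Delta+2$.
\end{conj}

Alon, McDiarmid, and Reed~\cite{AMR} showed that $\chi'_a(G)=O(\Delta)$. Esperet
and Parreau~\cite{EP} used entropy compression to get $4(\Delta-1)$, and
Kirousis, Livieratos, and Singh~\cite{KLS} recently got $3.142(\Delta-1)+1$.
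Exact results are known mostly for classes of graphs that have vertices of small
degree. For example, Cranston~\cite{cranston} proved that $\chi'_a(G)=\Delta$
for planar graphs with $\Delta$ sufficiently large.

Without vertices of small degree, the main test case has been graphs of large
girth. Alon, Sudakov, and Zaks~\cite{ASZ} proved Conjecture~\ref{conj1} for
girth at least $c\Delta\log\Delta$. For girth independent of $\Delta$,
Bernshteyn~\cite{bernshteyn} proved the bound $(2+\varepsilon)\Delta+o(\Delta)$,
and Cai, Perarnau, Reed, and Watts~\cite{CPRW} improved it to
$(1+\varepsilon)\Delta+O(1)$. In both results the required girth grows as
$\varepsilon\to0$, and it is remarked in~\cite{CPRW} that removing this
dependence probably needs a new approach. Our Main Theorem removes it, and also
lowers the error term to $1$.

Pairing up the colors of an acyclic edge-coloring partitions the edges into
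\emph{linear forests}, which are forests of maximum degree at most 2. So
Conjecture~\ref{conj1} is closely tied to the Linear Arboricity Conjecture of
Akiyama, Exoo, and Harary~\cite{AEH}.

\begin{conj}
\label{conj2}
The edges of every graph can be partitioned into $\lceil(\Delta+1)/2\rceil$
linear forests.
\end{conj}

See~\cite{LP,CDGHMM} for general bounds. Earlier exact results for graphs of
large girth need the girth to be linear in $\Delta$~\cite{alon,AMR26}. The first
part of the next corollary replaces this by a constant. The second part was
proved for fixed $\Delta$ by Ne\v{s}et\v{r}il and Wormald~\cite{NW}.

\begin{cor}
Let $g$ be as in the Main Theorem.
\begin{enumerate}
\item[(a)] Conjecture~\ref{conj2} holds for all $g$-sparse graphs.
\item[(b)] If $2\le\Delta\le n^{1/(g+2)}$ and $\Delta n$ is even, then a uniformly
random $\Delta$-regular graph on $n$ vertices has acyclic chromatic index
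$\Delta+1$, with probability tending to $1$ as $n\to\infty$.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), pair up the colors. In (b), a given set of $k\le g+1$ edges is present
with probability $O((\Delta/n)^k)$; see~\cite{mckay}. So the graph fails to be
$g$-sparse with probability $O(\Delta^{g+1}/n)$.
\end{proof}

Our constant $g$ is very large, and we do not compute it. We do not settle
Conjecture~\ref{conj1} for graphs with many short cycles.

We color the graph in rounds. Each round lowers the maximum degree of the
uncolored graph to about its square root, doubles its girth, and wastes no
color. In Section~\ref{structural-sec} we state this as our Structural Lemma and
deduce the Main Theorem. To carry out a round, we must eliminate six
configurations, which we do by recoloring along long random paths. These paths
depend on the current coloring, so the usual forms of the Local Lemma do not
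apply. In Section~\ref{decoding-sec} we prove a substitute, the Decoding Lemma.
In Section~\ref{reducibility-sec} we show that each of the six configurations is
reducible, which proves the Structural Lemma.

\section{The Structural Lemma}
\label{structural-sec}

We assume that $\Delta\ge2$, since otherwise the Main Theorem is trivial.
Logarithms are natural, and the length of a path is its number of edges. We
identify a set of edges with the spanning subgraph that it forms, but we write
$V(T)$ for the set of endpoints of an edge set $T$.

Let $G_0$ be a graph of maximum degree at most $\Delta$. Consider a partition of
$E(G_0)$ into a family $\M$ of $\Delta-d$ (possibly empty) matchings, one more
matching $T$, and a graph $H$ of maximum degree at most $d$. The members of $\M$
are the finished color classes, $H$ is still uncolored, and $T$ collects edges
for the last color. The \emph{hosts} are the graph $H\cup T$ and the graphs
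$H\cup T\cup M$ with $M\in\M$. This partition, together with a vertex set
$U\supseteq V(T)$, is a \emph{$(d,\gamma,\varepsilon)$-scaffold} if the
following hold.
\begin{enumerate}
\item[(S1)] Every two members of $\M$ together form a forest.
\item[(S2)] No host has a cycle of length at most $\gamma$.
\item[(S3)] In each host, any two vertices are joined by at most $2^\gamma$ paths
of length at most $2\gamma$.
\item[(S4)] In each host, every path on at most $\gamma$ vertices has at most
$\varepsilon\gamma$ vertices in $U$.
\end{enumerate}
We often use that, by (S2), a path of length at most $\gamma/2$ in a given host
is determined by its ends. A scaffold with sets $T',U'$ \emph{extends} one with
sets $T,U$ if $T\subseteq T'$, $U\subseteq U'$, and no edge of $T'\setminus T$
meets $U$.

\begin{struct-lem}
The following holds for every sufficiently large constant $C$. Suppose that
$d\ge C$, $\gamma\ge C$, $d^\gamma\ge\Delta^C$, $\varepsilon\le1/100$, and $\gamma$
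is a multiple of $64$. Let
\[
\delta=\gamma^{-1/10}+(\log d)^{-1/2},
\]
and let $b$ be the largest even integer that is at most $d^{1/2-\delta}$. Then
every $(d,\gamma,\varepsilon)$-scaffold extends to a
$(b,2\gamma,\varepsilon+11\gamma^{-1/2})$-scaffold.
\end{struct-lem}

The point is that $\gamma\log d$ hardly changes in a round. So when $d$ has
dropped to a constant, $\gamma$ is a large multiple of $\log\Delta$. At that
stage we finish with the next lemma, which adapts an argument from~\cite{ASZ}.

\begin{lem}
\label{lem:hit}
For each $C$ there is a $C'$ with the following property. Consider a
$(d,\gamma,\varepsilon)$-scaffold with $d\le C$ and $\gamma\ge C'\log\Delta$. Let
$U^+$ be a vertex set that contains at most $\gamma/20$ vertices of each path on
at most $\gamma$ vertices in a host. Let $\F$ be a family of at most $\Delta^2$
graphs of maximum degree at most $2$, each contained in $H$ or in $H\cup M$ for
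some $M\in\M$. Then $H-U^+$ has a matching $J$ such that
\begin{enumerate}
\item[(a)] $J$ contains an edge of every cycle of every member of $\F$; and
\item[(b)] each path on at most $\gamma$ vertices in a host has at most
$\gamma/100$ vertices in $V(J)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=C+2$, which bounds the degrees in all hosts. Choose $p>0$ small in terms
of $C$, and then $C'$ large. Put each edge of $H-U^+$ into $J$ independently with
probability $p$. Let $\xi=p/20$. For a bad event $B$ determined by $n_B$ edges,
let $x_B=\Pr(B)e^{\xi n_B}$. We show that, for each edge, the sum of $x_B$ over
the bad events involving that edge is at most $\xi/2$. Then the product of
$1-x_{B'}$, over the events $B'$ sharing an edge with $B$, is at least
$e^{-\xi n_B}$. So by the General Local Lemma~\cite{AS}, some $J$ avoids all bad
events. These are of three kinds.

(i) Two given adjacent edges are both in $J$. These contribute at most
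$2Dp^2e^{2\xi}$.

(ii) A given path on $\gamma$ vertices in a member of $\F$ has no edge in $J$. At
most $\gamma/2$ of its edges lie outside $H$ and at most $\gamma/10$ meet $U^+$,
so at least $\gamma/4$ lie in $H-U^+$. Each edge lies on at most
$\Delta^2\gamma$ such paths. So these contribute at most
$\Delta^2\gamma e^{-p\gamma/5}$.

(iii) A given set of $\lceil\gamma/200\rceil$ edges, all meeting one path on at
most $\gamma$ vertices in a host, is contained in $J$. Each edge is in at most
$\Delta\cdot2\gamma^2D^\gamma\cdot2^{D\gamma}$ such sets, and each has
$x_B\le(3p)^{\gamma/200}$. Since $p$ is small, these contribute at most
$\Delta2^{-\gamma}$.

Each contribution is at most $\xi/6$, as required. Avoiding (i) makes $J$ a
matching. Avoiding (ii) gives (a), by (S2). Avoiding (iii) gives (b).
\end{proof}

\begin{proof}[Proof of the Main Theorem, assuming the Structural Lemma]
Fix a large $C$ for which the Structural Lemma holds, and take $C'$ from
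Lemma~\ref{lem:hit}. Let $\gamma_0$ be a multiple of 64 that is large in terms of
$C$ and $C'$. Let $g=10\gamma_0$, and let $G$ be $g$-sparse.

\textbf{The first scaffold.}
Any two cycles of length at most $4\gamma_0$ are at distance more than
$2\gamma_0$, since $G$ is $g$-sparse. Let $T_0$ consist of one edge from each
such cycle, and let $G_0=G-T_0$. So $G_0$ has girth more than $4\gamma_0$. Let
$U_0$ consist of the vertices of $V(T_0)$ and their neighbors. A path in $G_0$ on
at most $\gamma_0$ vertices comes within distance 1 of at most one edge of $T_0$.
It also has at most three vertices in each closed neighborhood of $G_0$. So it
has at most six vertices in $U_0$. Thus $H=G_0$, $\M=\emptyset$, $T=\emptyset$,
and $U=U_0$ form a $(\Delta,\gamma_0,6/\gamma_0)$-scaffold.

\textbf{The rounds.}
Let $d_0=\Delta$ and $\gamma_i=2^i\gamma_0$. As long as $d_i\ge C$, let $\delta_i$
and $d_{i+1}$ be the numbers $\delta$ and $b$ that the Structural Lemma defines
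from $d_i$ and $\gamma_i$. At each step $\gamma_i$ doubles and $\log d_i$ at least
halves, so
\[
\sum_i\delta_i\le15\gamma_0^{-1/10}+4(\log C)^{-1/2}\le\frac18
\qquad\text{and}\qquad
\frac6{\gamma_0}+\sum_i11\gamma_i^{-1/2}\le\frac1{100}.
\]
Also $d_{i+1}\ge d_i^{1/2-2\delta_i}$, so
$\gamma_{i+1}\log d_{i+1}\ge(1-4\delta_i)\gamma_i\log d_i$. Hence
$d_i^{\gamma_i}\ge\Delta^{\gamma_0/2}\ge\Delta^C$ for all $i$. So we can apply the
Structural Lemma repeatedly (possibly zero times) until we reach a
$(d,\gamma,1/100)$-scaffold $(\M,T,H,U)$ with $d<C$. It has
$\gamma\ge\gamma_0\log\Delta/(2\log C)\ge C'\log\Delta$. Further, $U_0\subseteq U$
and no edge of $T$ meets $U_0$.

\textbf{The last $d$ matchings.}
We apply Lemma~\ref{lem:hit} to this scaffold three times, getting matchings
$J_1,J_2,J_3$. Each time, $U^+$ consists of $U$ and the endpoints of the earlier
$J_i$. This is allowed by (S4) and (b).

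If $d$ is even, let $J_1=M_0=\emptyset$. Suppose $d$ is odd. By K\H{o}nig's
edge-coloring theorem, the bipartite double cover of $H$ has a matching that
covers all its vertices of degree $d$. The projection $F_0\subseteq H$ of this
matching covers all vertices of degree $d$ in $H$. Each component of $F_0$ is a
single edge, a cycle, or a path whose ends have degree less than $d$ in $H$. Get
$J_1$ from $\F=\{F_0\}$. Each component of $F_0-J_1$ is a single edge or a path
with an end of degree less than $d$ in $H-J_1$. So $F_0-J_1$ has a matching $M_0$
that covers all vertices of degree $d$ in $H-J_1$.

In both cases, $H-J_1-M_0$ has maximum degree at most $2\lfloor d/2\rfloor$. By
Petersen's 2-factor theorem, it splits into $\lfloor d/2\rfloor$ graphs of maximum
degree at most 2. Get $J_2$ from this family. Once $J_2$ is deleted, each of these
graphs is a linear forest, and so splits into two matchings. Thus $H-J_1-J_2$
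splits into $d$ matchings. Together with $\M$, we now have $\Delta$ matchings. Get
$J_3$ from the family of all unions of two of them that are not both in $\M$, and
delete $J_3$. By (a) and (S1), every two of our $\Delta$ matchings now form a
forest.

\textbf{The last color.}
Let $T^*=T\cup J_1\cup J_2\cup J_3$. This is a matching that avoids $U_0$. So
$T^*\cup T_0$ is a matching, and we give it color $\Delta+1$. Suppose a 2-colored
cycle uses this color. The cycle has no edge in $T_0$, because no other edge of
color $\Delta+1$ is within distance 1 of such an edge. So the cycle lies in a
host, has more than $\gamma$ vertices, and has all its vertices in $V(T^*)$. But a
path on $\gamma$ vertices in a host has at most $4\gamma/100$ vertices in
$V(T^*)$, a contradiction.
\end{proof}

\section{The Decoding Lemma}
\label{decoding-sec}

An entropy compression proof reconstructs the history of a random process from
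its final state. For us, one step recolors along long paths. Just after the step,
these paths can be traced in the coloring. But later steps may cross them and
destroy the trail. Our remedy is to undo the steps out of order: whenever we meet
a later step while tracing, we undo that step first. Each step is undone only
once, however many others it crosses.

Let $V$ be a finite set, and let $\Omega$ be a finite nonempty set of
\emph{states}, each of which assigns a \emph{value} to every vertex of $V$. Each
state $\sigma$ has a \emph{weight} $w(\sigma)>0$. A \emph{move} consists of a
nonempty subset of $V$, called its \emph{support}, an old value and a new value
(possibly equal) for each vertex of the support, and perhaps further data. It
applies to a state that has the old values, and it replaces them by the new
values. An \emph{$s$-repair} of $\sigma\in\Omega$ is a probability distribution
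$p_\sigma$ on finitely many moves, each leading from $\sigma$ to a state in
$\Omega$, whose supports have size at most $s$ and all contain a common vertex.

A \emph{decoder} is a randomized procedure that is given a starting vertex, asks
for the values of vertices one at a time, and outputs a move (or fails). It
\emph{recovers} a move $\mu$ if it asks only about vertices in the support of
$\mu$ and, on being told their new values, outputs $\mu$. Let $1/\cost(\mu)$ be
the minimum, over all starting vertices in the support of $\mu$, of the
probability that it recovers $\mu$. If a move $\mu$ of a repair leads from $\sigma$
to $\sigma'$, then its \emph{price} is
\[
p_\sigma(\mu)\cdot\frac{w(\sigma)}{w(\sigma')}\cdot\cost(\mu).
\]

\begin{dec-lem}
Fix a decoder and an integer $s\ge2$. Call a state in $\Omega$ \emph{repairable}
if it has an $s$-repair in which every move has price at most $1/(8s)$. Then some
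state in $\Omega$ is not repairable.
\end{dec-lem}

\begin{proof}
Suppose not, and fix such a repair for every state. Start from a fixed state
$\sigma_0$ and make $n$ random moves, each drawn from the repair of the current
state. Call the resulting sequence $R=(\mu_1,\ldots,\mu_n)$ a \emph{run}. Its
\emph{record} lists, for each vertex, the moves whose support contains that
vertex, in order. Distinct runs have distinct records. Indeed, at the first step
where two runs differ, the two moves come from the same repair, so their supports
share a vertex, and the lists of this vertex differ.

We may assume that when the decoder recovers a move, it asks about each vertex of
the support exactly once. The following procedure tries to find the record from
the final state $\sigma_n$. It keeps a current value for each vertex, initially
given by $\sigma_n$, and a list for each vertex, initially empty. It uses a coin
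that shows heads with probability $1/s$. It calls $\textsc{Clear}(x)$ for each
$x\in V$ in turn, and then outputs the lists.
\begin{description}
\item[\normalfont$\textsc{Clear}(x)$:] Toss the coin until it shows tails. After
each head, call $\textsc{Undo}(x)$.
\item[\normalfont$\textsc{Undo}(z)$:] Run the decoder from $z$, with a fresh random
seed. Whenever it asks about a vertex $x$, first call $\textsc{Clear}(x)$, and
then answer with the current value of $x$. When it outputs a move $\mu$, give each
vertex in the support of $\mu$ its old value, and put $\mu$ at the front of its
list.
\end{description}

Fix a run $R$. We describe random outcomes that produce its record. At any moment
some of the steps $1,\ldots,n$ have been undone. The \emph{top step} at $x$ is the
last step, not yet undone, whose support contains $x$. We maintain two properties
for each $x$. First, among the steps whose support contains $x$, those undone form
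a final segment. Second, $x$ holds the new value from its top step, or its value in
$\sigma_0$ if it has no top step.

In an outermost call $\textsc{Clear}(x)$, we want heads exactly as long as $x$ has
a top step. Now consider a call $\textsc{Undo}(z)$, made when the top step at $z$
is $i$. We want a seed with which the decoder recovers $\mu_i$. When this decoder
asks about $x$, we want heads exactly as long as the top step at $x$ is later than
$i$. We claim that the call then undoes step $i$, otherwise undoes only later
steps, and maintains both properties. We use downward induction on $i$. By
induction, the inner calls undo only steps later than $i$. So when a question about
$x$ is answered, the top step at $x$ is $i$, and it remains so until the decoder
stops. Thus the decoder is told the new values of $\mu_i$ and outputs $\mu_i$. At
that moment $i$ is the top step on the whole support of $\mu_i$. So restoring the
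old values maintains both properties, which proves the claim.

With these outcomes, each step is undone exactly once, and the output is the record
of $R$. Step $i$ needs one head, at most $s$ tails, and a seed that is suitable
with probability at least $1/\cost(\mu_i)$, whatever the starting vertex. The
outermost calls need $|V|$ more tails. Since $(1-1/s)^s\ge1/4$, the record of $R$
is output with probability at least
\[
2^{-|V|}\prod_{i=1}^n\frac1{4s\cost(\mu_i)}
\ \ge\ 2^{n-|V|}\Pr(R)\,\frac{w(\sigma_0)}{w(\sigma_n)}.
\]
These probabilities sum to at most 1 over the runs with a given final state. Hence
$1=\sum_R\Pr(R)\le2^{|V|-n}\sum_{\sigma\in\Omega}w(\sigma)/w(\sigma_0)$, which is
false for large $n$.
\end{proof}

\section{Reducibility}
\label{reducibility-sec}

In this section we prove the Structural Lemma. Fix a scaffold $(\M,T,H,U)$ as in
its statement, and let
\[
m=d-b,\qquad N=d^\gamma,\qquad Q=\lceil N^{1/100000}\rceil,\qquad
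S=Q^{10},\qquad L=40\gamma Q^{11},\qquad s=Q^{12}.
\]
We write $o(1)$ for a quantity that tends to 0 as $C\to\infty$, uniformly over all
parameters allowed by the lemma. Constants hidden in $O(\cdot)$ are absolute. By
hypothesis, each of $\Delta$, $2^{O(\gamma)}$, and $d^{O(\sqrt\gamma)}$ is
$N^{o(1)}$, or equivalently $Q^{o(1)}$. Also $b^\gamma=N^{1/2-o(1)}$, and
$d^\delta\ge e^{\sqrt{\log d}}$ tends to infinity with $C$.

Give each vertex $d$ \emph{slots}, and assign its edges in $H$ to distinct slots.
So each edge of $H$ has two slots, and some slots may be empty. We call
$1,\ldots,m$ \emph{colors}. A \emph{state} consists of a set $K\subseteq E(H)$ of
\emph{cut} edges and a labeling of the slots, subject to two conditions.
\begin{itemize}
\item At each vertex, each color labels one slot, and the other $b$ slots have
label 0.
\item The two slots of each edge of $H$ that is not cut have the same label.
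\end{itemize}
An edge of $H$ that is not cut is \emph{live}, and its label is that of its slots.
Let $Z$ be the set of live edges with label 0. A slot is \emph{dead} if it is empty
or its edge is cut. The value of a vertex consists of the labels of its slots and
the set of cut edges incident to it. Let $\Omega$ be the set of states in which no
cut edge meets $U$.

The live edges of each color form a matching, which we call a \emph{new class}. A
\emph{class} is a new class or a member of $\M$. A path is \emph{alternating} if its
edges alternate between two classes, at least one of them new. A \emph{new host} is
a graph $Z\cup T\cup K\cup M$, where $M$ is a class. Each alternating path and each
new host is contained in a host. We seek a state in $\Omega$ with none of the
following six configurations:
\begin{enumerate}
\item[(C1)] six cut edges that all meet one path on at most $\sqrt\gamma$ vertices
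in a host;
\item[(C2)] two cut edges with a common end;
\item[(C3)] an alternating path on $L$ vertices;
\item[(C4)] an alternating path of length at least $\gamma/2$ whose ends are at
distance at most $\gamma/32$ in $H$;
\item[(C5)] a cycle of length at most $2\gamma$ in a new host;
\item[(C6)] two vertices joined in a new host by more than $2^{2\gamma}$ paths of
length at most $4\gamma$.
\end{enumerate}

\begin{lem}
\label{lem:enough}
If a state has no (C1), then each path on at most $\gamma$ vertices in a host has
at most $\varepsilon\gamma+11\sqrt\gamma\le\gamma/50$ vertices in $U\cup V(K)$. If
some state in $\Omega$ has none of (C1)--(C6), then our scaffold extends as the
Structural Lemma claims.
\end{lem}
\begin{proof}
Split the path into at most $1.1\sqrt\gamma$ paths, each on at most $\sqrt\gamma$
vertices. Each of these has at most 10 vertices in $V(K)$. With (S4), this proves
the first statement.

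For the second, add the $m$ new classes to $\M$, and replace $H$, $T$, and $U$ by
$Z$, $T\cup K$, and $U\cup V(K)$. The graph $Z$ has maximum degree at most $b$. The
set $T\cup K$ is a matching, since $K$ avoids $U$ and there is no (C2). A cycle in
the union of two classes, one of them new, would have length more than $\gamma$.
Deleting one of its edges in a new class would leave (C4). So (S1) holds. We get
(S2) and (S3) because there is no (C5) or (C6). We get (S4) by applying the first
statement to both halves of a path.
\end{proof}

Let $\ex(\sigma)$ be $|K|$ minus the size of a largest matching in $K$. The weight
of a state $\sigma$ is
\[
w(\sigma)=S^{-|K|}\,b^{-|Z|}\,Q^{-3\ex(\sigma)}.
\]
Call a configuration \emph{reducible} if there is a decoder for which the following
holds: every state in $\Omega$ that has this configuration, but no earlier one on
our list, has an $s$-repair in which all prices are at most $Q^{-13+o(1)}$. We will
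show that all six configurations are reducible.

Our decoders know the scaffold, and they work by guessing. To \emph{guess} one of
$k$ possibilities is to choose one uniformly at random. We say that this guess
costs $k$. The cost of a move is then at most the product of the costs of the
guesses needed to recover it.

\subsection*{Worms}

Five of the six repairs come from one construction. We change the labels of a few
edges in the configuration. Each change leaves a vertex with the wrong set of
labels, and we carry this error away along a random path, called a worm.

Let $\sigma$ be a state. Let $W$, the \emph{core}, be a subgraph of a host with no
isolated vertices and with at most $L$ vertices. The slots of the edges in
$E(W)\cap E(H)$ are \emph{core slots}. A \emph{return path} at $u\in V(W)$ is a path
in $H$ of length at most $\gamma/32$ that starts at $u$ with an edge not in $W$ and
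ends in $V(W)$. The vertex $u$ is \emph{free} if it has degree at most 8 in $W$ and
has no return path. Let $F\subseteq E(W)\cap E(H)$ be a set of at most $\gamma^2$
edges, all of whose ends are free. We apply one of three rules to the edges of $F$.
\begin{enumerate}
\item[(R1)] \emph{Paint.} The edges are in $Z$, and each receives a color.
\item[(R2)] \emph{Erase.} The edges are in a new class, and each receives label 0.
\item[(R3)] \emph{Mend.} The edges are cut, and each becomes live with label 0.
\end{enumerate}
The \emph{plan} consists of $W$, $F$, the rule, and the labels in $\sigma$ of the
slots of $F$.

Each slot of $F$ whose label must change starts a \emph{worm}. This worm has a color
$c$, namely the nonzero one among the old and new labels of the slot. The slot is
its first \emph{in-slot}, and the vertex $x_0$ of the slot is its \emph{root}. We
choose an \emph{out-slot} at the root as follows.

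Under (R1), we treat the edges of $F$ in order. Each gets a uniformly random color
that is on no core slot at its ends and was not chosen for an adjacent edge of $F$.
There are at least $m/2$ choices. The out-slot of a worm of color $c$ is the slot
labeled $c$ at its root. Under (R2) and (R3), we treat the worms in order. The
out-slot is a uniformly random slot labeled 0 at the root that is not a core slot
and was not chosen before. There are at least $b/2$ choices. In all cases, the
out-slots at the roots are distinct and are not core slots.

Now the worms grow independently, with all labels read in $\sigma$. Let $U^*=U$ if
$\sigma$ has (C1), and let $U^*=U\cup V(K)$ otherwise. A worm of color $c$ first
chooses $t\in\{1,\ldots,S\}$ uniformly at random. Suppose it has reached $x_i$ and
has an out-slot there.
\begin{itemize}
\item If the out-slot is dead, then the worm stops. Otherwise the out-slot belongs
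to a live edge $x_ix_{i+1}$. Call this edge \emph{eligible} if $i\ge1$, its label is
$c$, and it does not meet $U^*$.
\item If it is the $t$th eligible edge of the worm, then the worm \emph{marks} it and
stops at $x_{i+1}$.
\item Otherwise the slot of this edge at $x_{i+1}$ is the in-slot there. If its
label is 0, then the out-slot at $x_{i+1}$ is the slot labeled $c$. If its label is
$c$, then the out-slot is a uniformly random one of the $b$ slots labeled 0.
\end{itemize}
So a worm is a nonbacktracking walk in $H$ whose labels alternate between 0 and
$c$. The worms \emph{succeed} if their nonroot vertices are all distinct (within
each worm and between worms) and lie outside $W$.

\begin{lem}
\label{lem:worms}
Each worm has at most $\gamma S+1$ vertices, and $W$ and the worms together have at
most $s$ vertices. The worms succeed with probability at least $1/2$.
\end{lem}
\begin{proof}
By (S2), any $\gamma$ consecutive nonroot vertices of a worm form a path. This path
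has at least $\gamma/2-1$ disjoint edges labeled $c$. By (S4) and
Lemma~\ref{lem:enough}, at most $\gamma/50$ of them meet $U^*$, so one is eligible.
This gives the first bound. The second follows, since
$L+2\gamma^2(\gamma S+1)\le Q^{11+o(1)}$.

Fix the choices at the roots, and let $r=\gamma/64$. We first show that the vertices
$x_i$ with $1\le i<r$, over all worms, are distinct and lie outside $W$. They lie
outside $W$ because the roots are free. Those on one worm are distinct by (S2).
Suppose two worms share such a vertex. If they have the same root, then they start
with different edges, and we get a cycle contradicting (S2). Otherwise we get a path
of length less than $2r$ between their roots with no edge in $W$, which is a return
path.

So in any failure, some vertex $x_i$ of a worm, with $i\ge r$, equals a vertex $y$
that is in $W$, or is on another worm, or comes more than $\gamma$ steps earlier on
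the same worm. Condition on the other worms, on $t$, and on $x_0,\ldots,x_{i-r}$.
This determines $y$. By (S2), the event $x_i=y$ determines the path
$x_{i-r}\cdots x_i$. To follow this path, the worm must make at least $r/2-1$
prescribed choices, each of probability $1/b$. So the probability of failure is at
most $s^2b^{1-r/2}=Q^{24}N^{-1/256+o(1)}<1/2$.
\end{proof}

To \emph{execute} the plan, we sample the worms conditioned on success. We exchange
the labels of each in-slot and its out-slot, cut the marked edges, and, under (R3),
make the edges of $F$ live. The resulting move consists of the plan, the worms, and
the old and new values on its support, which is the set of vertices of $W$ and of
the worms.

The result $\sigma'$ is a state. Indeed, the exchanges use disjoint pairs of slots,
each pair at one vertex. The two slots of each unmarked worm edge change in the same
way, and the last out-slot of each worm is dead in $\sigma'$. We record three more
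facts.
\begin{enumerate}
\item[(F1)] The edges of $W$ outside $F$ keep their labels, and remain live or cut as
before.
\item[(F2)] No marked edge meets $U$. So if $\sigma\in\Omega$, then executing the plan
is an $s$-repair.
\item[(F3)] We have $\ex(\sigma')\le\ex(\sigma)+2|F|$. If $\sigma$ has no (C1), then the
marked edges are disjoint from each other and from all cut edges of $\sigma$, so
$\ex(\sigma')\le\ex(\sigma)$.
\end{enumerate}
For (F3), note that deleting an edge from $K$ never increases $\ex$. Adding an edge
increases it by at most 1, and adding an edge disjoint from all others does not
change it.

We can now see that $\Omega$ is nonempty. Start with all edges of $H$ cut, and with
any labeling that meets the condition at each vertex. While some cut edge meets $U$,
mend it, using that single edge as the core. Its ends are free by (S2), and the
process stops by (F2).

The next lemma is the key calculation. It shows that the length of a worm has no
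effect on the price. Say that a procedure \emph{finds the plan at cost $\kappa$} if,
started at any vertex of $W$, it outputs the plan with probability at least
$1/\kappa$ while reading only the new values of vertices in $W$.

\begin{lem}
\label{lem:price}
From a procedure that finds the plan at cost $\kappa$, we can build a decoder for
which each move executing the plan has price at most
\[
Q^{10+o(1)}\cdot\kappa\cdot\pi^{|F|}\cdot Q^{3(\ex(\sigma')-\ex(\sigma))},
\]
where $\pi=32b/m$ under (R1), $\pi=16/b$ under (R2), and $\pi=b/S$ under (R3).
\end{lem}
\begin{proof}
Consider a vertex at which a given worm has an in-slot. Call it \emph{random} if the
old label of this slot is $c$, and \emph{forced} if it is 0. The two kinds alternate
along the worm. The root is forced under (R1), and random under (R2) and (R3).

The decoder first guesses whether its starting vertex $z$ is in $W$. Suppose it is.
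The decoder finds the plan. It then knows the root, first in-slot, and color of every
worm (under (R1) it reads the color). It follows each worm from its root, using the
new labels. At a random vertex the in-slot now has label 0, and the out-slot is the
unique slot now labeled $c$. At a forced vertex the in-slot now has label $c$, and the
decoder guesses the out-slot among the $b$ slots now labeled 0. It continues until an
out-slot is dead, and then guesses whether the worm marked an edge there. This
determines the move.

Take a worm with $\alpha$ random and $\beta$ forced vertices. Let $\eta=1$ if it marks
an edge, and $\eta=0$ otherwise. It contributes at most $2b^{-\alpha}S^{-\eta}$ to the
probability of the move, and it contributes $2b^\beta$ to the cost. The edge entering a
nonroot random vertex joins $Z$, and the edge entering a nonroot forced vertex leaves
$Z$. A marked edge is in $Z$ neither before nor after the move. So the worm contributes
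$S^\eta b^{\alpha-\beta\pm1}$ to $w(\sigma)/w(\sigma')$, with the plus sign exactly when
its root is forced. The product of these three factors is $4b$ if the root is forced,
and $4/b$ if it is random.

A painted edge has two worms, gets its color with probability at most $2/m$, and leaves
$Z$. In total it contributes at most $(4b)^2\cdot(2/m)\cdot b^{-1}=32b/m$. An erased edge
has two worms and joins $Z$, so it contributes at most $(4/b)^2b=16/b$. A mended edge
leaves $K$ and joins $Z$, and each of its worms contributes at most $4/b\le1$, so it
contributes at most $b/S$. Conditioning on success multiplies the probability by at most
2. The change in $\ex$ gives the last factor in the lemma.

Finally, suppose that $z$ is the vertex $x_i$ of some worm, with $i\ge1$. The decoder
guesses $i$, the color $c$, and the edge $x_{i-1}x_i$, at cost at most $\gamma Sd^2$. It
then walks back to the root. At each vertex it knows the out-slot and needs the in-slot.
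At a forced vertex this is the slot now labeled $c$, and at a random vertex it is one of
the $b$ slots now labeled 0. The new label of the out-slot tells which case holds. From
the root, the decoder proceeds as above, but it omits the guesses for this worm at
$x_0,\ldots,x_{i-1}$. Since random and forced vertices alternate, the walk back costs at
most $b$ times as much as the omitted guesses. So the cost grows by a factor of at most
$\gamma Sd^2b=Q^{10+o(1)}$.
\end{proof}

\subsection*{The six configurations}

In each proof below, $\sigma\in\Omega$ has the configuration in question and no earlier
one.

\begin{lem}
\label{lem:C12}
Configurations (C1) and (C2) are reducible.
\end{lem}
\begin{proof}
For (C1), let $W$ consist of the path and the six cut edges, and mend these six edges.
For (C2), let $W$ consist of the two cut edges, and mend both. In each case $W$ is
connected, has maximum degree at most 8, and has at most $\sqrt\gamma+6$ edges. A return
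path would give a cycle contradicting (S2), so all vertices of $W$ are free.

To find the plan, guess the host, a closed walk from the starting vertex that traverses
each edge of $W$ twice, the set $F$, and the old labels. This costs
$\Delta d^{O(\sqrt\gamma)}=Q^{o(1)}$. For (C1), Lemma~\ref{lem:price} and (F3) bound the
price by $Q^{10-60+36+o(1)}=Q^{-14+o(1)}$. For (C2), deleting two adjacent edges from $K$
lowers $\ex$ by at least 1, and adding the marked edges does not change it. So the price
is at most $Q^{10-20-3+o(1)}=Q^{-13+o(1)}$.
\end{proof}

\begin{lem}
Configuration (C3) is reducible.
\end{lem}
\begin{proof}
Here we need no worms. Let $c$ be the color of a new class used by the path. Split the
path into 40 disjoint subpaths, each on $\gamma Q^{11}$ vertices. By
Lemma~\ref{lem:enough}, each subpath has at least $Q^{11}$ edges of color $c$ that do not
meet $U\cup V(K)$. In each subpath, cut one such edge, chosen uniformly and independently.
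Change no labels, and let the support be the vertex set of the path. Each move has
probability at most $Q^{-440}$. It leaves $Z$ and $\ex$ unchanged, so
$w(\sigma)/w(\sigma')=S^{40}=Q^{400}$.

The decoder guesses the two classes, in order, and the position of its starting vertex on
the path. This costs at most $\Delta^2L=Q^{11+o(1)}$. Since the labels of slots are
unchanged, it can then read off the whole path. The cut edges on the path are exactly
those cut by the move. So the price is at most $Q^{-29+o(1)}$.
\end{proof}

\begin{lem}
Configuration (C4) is reducible.
\end{lem}
\begin{proof}
Let $W=y_0\cdots y_n$ be a shortest instance of (C4). We have $n+1<L$, since there is no
(C3), and $n>31\gamma/32$, by (S2). We claim that every interior vertex $y_i$ is free.
Suppose a return path joins $y_i$ to $y_j$. The subpath of $W$ between $y_i$ and $y_j$ is
shorter than $W$, so by minimality its length is less than $\gamma/2$. Its union with the
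return path contains a cycle that contradicts (S2). This proves the claim.

Let $Y=y_1\cdots y_{\gamma/2+1}$, and let $c$ be the color of a new class used by $W$. Let
$F$ consist of the $\gamma/4$ edges of $Y$ with color $c$. We erase $F$.

To find the plan, first guess the two classes in order, the color $c$, the length $n$, and
the position of the starting vertex. This costs $O(\Delta^2L^2)=Q^{22+o(1)}$. By (F1), we
can now follow the edges of $W$ outside $F$ without guessing. If we start in the interior of
$Y$, then we walk to the nearer end of $Y$. On the way we cross at most $\gamma/8$ edges of
$F$, and we guess each among the $b$ slots now labeled 0. We are now on one of the two paths
$y_0y_1$ and $y_{\gamma/2+1}\cdots y_n$, and we read off this path. So we know one end of
$W$. We guess the other end among the at most $d^{\gamma/32+1}$ vertices within distance
$\gamma/32$ in $H$, and read off the other path. Now we know both ends of $Y$. These
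determine $Y$, since it has length $\gamma/2$ and lies in a known host.

Thus $\kappa\le Q^{22+o(1)}b^{\gamma/8}d^{\gamma/32}$. By Lemma~\ref{lem:price} and (F3), the
price is at most
\[
Q^{32+o(1)}\,b^{\gamma/8}\,d^{\gamma/32}\,(16/b)^{\gamma/4}
=Q^{32}N^{-1/32+o(1)}\le Q^{-13}.\qedhere
\]
\end{proof}

For (C5) and (C6), we choose a core $W$ in a new host and paint all edges of $E(W)\cap Z$
whose ends are free. In this case
\begin{equation}
\label{eq:pi}
\pi=32b/m\le64\,d^{-1/2-\delta}\le d^{-1/2}.
\end{equation}
The next lemma shows that we paint many edges.

\begin{lem}
\label{lem:many}
Suppose $\sigma$ has no (C1).
\begin{enumerate}
\item[(a)] Each path of length at least $\gamma/4$ in a new host has at least $\gamma/10$
edges in $Z$.
\item[(b)] If a core $W$ is the union of $k$ edge-disjoint paths, each of length at most
$\gamma/4$, then at most $4k^3$ edges of $W$ have an end that is not free.
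\end{enumerate}
\end{lem}
\begin{proof}
(a) Let the new host be $Z\cup T\cup K\cup M$, and take a subpath of length $\gamma/4$. At
most $\gamma/8$ of its edges are in $M$. By Lemma~\ref{lem:enough}, at most $\gamma/50$ are
in $T\cup K$. The rest are in $Z$.

(b) Call the $k$ paths \emph{pieces}. By (S2), two pieces share at most one vertex. So at most
$k^2$ vertices have degree more than 2 in $W$. For each vertex $u$ with a return path, choose a
shortest one, $R_u$. It has no edge in $W$. Assign to $u$ a pair $(P,P')$ of pieces such that
$P$ contains $u$ and $P'$ contains the other end of $R_u$. By (S2), we have $P\ne P'$. Suppose
that distinct vertices $u$ and $v$ are assigned the same pair. Then $R_u\cup P'\cup R_v$
contains a $u,v$-path of length at most $\gamma/4+\gamma/16$ with no edge in $P$. As $P$ also
contains a $u,v$-path, this contradicts (S2). So at most $k^2$ vertices have a return path. In
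all, at most $2k^2$ vertices are not free, and each has degree at most $2k$ in $W$.
\end{proof}

\begin{lem}
Configuration (C5) is reducible.
\end{lem}
\begin{proof}
Let $W$ be the cycle. Its length is more than $\gamma$ and at most $2\gamma$, so
Lemma~\ref{lem:many} gives $|F|\ge\gamma/10-O(1)$. To find the plan, guess the host and one edge
of $W$ at the starting vertex. By (S3), there are at most $2^\gamma$ possibilities for the rest of
$W$, and then at most $2^{2\gamma}$ for $F$. So $\kappa=Q^{o(1)}$. By Lemma~\ref{lem:price}, (F3),
and~\eqref{eq:pi}, the price is at most $Q^{10}N^{-1/20+o(1)}\le Q^{-13}$.
\end{proof}

\begin{lem}
\label{lem:C6}
Configuration (C6) is reducible.
\end{lem}
\begin{proof}
Let $\mathcal P$ be a set of more than $2^{2\gamma}$ paths from $u$ to $v$, each of length at most
$4\gamma$, in the new host $Z\cup T\cup K\cup M$. Let $X$ be a host containing this new host. Let
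$j=\lceil200/\delta\rceil$, and note that $j=O(\gamma^{1/10})$.

\textbf{The core.}
Let $W_0$ consist of the vertices $u$ and $v$. For $i=1,\ldots,j$, we find a subpath $P_i$ of a
member of $\mathcal P$, of length at least $\gamma/4$, that meets $W_{i-1}$ exactly in its two ends.
We then let $W_i=W_{i-1}\cup P_i$. To see that $P_i$ exists, note that $W_{i-1}$ has at most
$4\gamma j+2\le\gamma^2$ vertices. If there is no $P_i$, then on each member of $\mathcal P$,
successive vertices of $W_{i-1}$ are less than $\gamma/4$ apart. So we can greedily choose at most 16
vertices of $W_{i-1}$ that split this member into paths of length at most $\gamma/2$. By (S2), this
sequence of vertices determines the member. Hence $|\mathcal P|\le(\gamma^2+1)^{16}<2^{2\gamma}$, a
contradiction.

Let $W=W_j$, and let $h_i$ be the number of edges of $P_i$ in $Z$. The paths $P_i$ are edge-disjoint,
so $W$ is the union of at most $16j$ edge-disjoint paths of length at most $\gamma/4$. By
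Lemma~\ref{lem:many},
\begin{equation}
\label{eq:h}
\gamma/10\le h_i\le4\gamma\qquad\text{and}\qquad|F|\ge\sum_ih_i-O(\sqrt\gamma).
\end{equation}

\textbf{Finding the plan.}
Guess $X$ and $M$. Every vertex of $W$ is within distance $4\gamma$ of both $u$ and $v$ in $X$, so we
can guess $u$ and $v$ at cost $N^{8+o(1)}$. Now we find $P_1,\ldots,P_j$ in turn. For $P_i$, guess its
ends in $W_{i-1}$ and its length. For each position along $P_i$, guess which of $F$, $Z\setminus F$,
$T$, $K$, and $M$ contains the edge in that position. This costs $2^{O(\gamma)}$.

Split $P_i$ at a middle vertex into two halves, each of length at most $2\gamma$. One half has at most
$h_i/2$ edges in $Z$, and we trace this half from its end in $W_{i-1}$. We guess each of its edges in
$Z$ at cost $d$. Its edges in $T$, $K$, and $M$ need no guess. This is because they are unchanged, by
(F1), and each of these three sets is a matching after the move. (For $K$ we use (F3) and the absence
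of (C1) and (C2).) We now know both ends of the other half, so by (S3) we can guess it at cost
$2^\gamma$. Altogether,
\[
\kappa\le N^{8+o(1)}\prod_{i=1}^j2^{O(\gamma)}d^{h_i/2}.
\]

\textbf{The price.}
By~\eqref{eq:pi} and~\eqref{eq:h},
\[
\kappa\pi^{|F|}\le N^{8+o(1)}\prod_{i=1}^j2^{O(\gamma)}d^{-\delta h_i}
\le N^{8+o(1)}\bigl(2^{O(\gamma)}d^{-\delta\gamma/10}\bigr)^j.
\]
Since $d^\delta$ tends to infinity with $C$, we have
$2^{O(\gamma)}d^{-\delta\gamma/10}\le N^{-\delta/20}$. As $j\delta\ge200$, we get
$\kappa\pi^{|F|}\le N^{-2+o(1)}$. By Lemma~\ref{lem:price} and (F3), the price is at most
$Q^{10}N^{-2+o(1)}\le Q^{-13}$.
\end{proof}

\begin{proof}[Proof of the Structural Lemma]
We showed above that $\Omega$ is nonempty. Lemmas~\ref{lem:C12}--\ref{lem:C6} give a decoder for each
of the six configurations. Combine them into one decoder, which begins by guessing which of the six to
run. Now every state in $\Omega$ that has one of (C1)--(C6) has an $s$-repair in which all prices are
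at most $6Q^{-13+o(1)}$. For large $C$ this is at most $1/(8s)$. By the Decoding Lemma, some state in
$\Omega$ has none of (C1)--(C6). So we are done by Lemma~\ref{lem:enough}.
\end{proof}

\section*{Acknowledgments}
This work began from a reading of Cranston's paper~\cite{cranston}, and it borrows several ideas from
elsewhere. Breaking long 2-colored cycles with a sparse random matching, as in Lemma~\ref{lem:hit}, is
due to Alon, Sudakov, and Zaks~\cite{ASZ}; a related idea appears in~\cite{alon}. The Decoding Lemma
descends from the work of Moser and Tardos~\cite{MT}, which Esperet and Parreau~\cite{EP} brought to
acyclic edge-coloring. Our prices are modeled on the charges of Achlioptas, Iliopoulos, and
Kolmogorov~\cite{AIK}, and reordering steps that do not interact is also central
in~\cite{kolmogorov}. Stopping an alternating path at a random place comes from work on multi-step
Vizing chains~\cite{GP,bernshteyn2}, which Bernshteyn and Dhawan~\cite{BD} analyzed by entropy
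compression. Random alternating walks were used to find perfect matchings by Goel, Kapralov, and
Khanna~\cite{GKK}. The word ``worm'' is from statistical physics~\cite{PS}.

\end{document}
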